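\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}
\def\H{\mathcal H}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Christoffel--Minkowski problem with general data]{Regularity in the Christoffel--Minkowski problem without a convexity condition on the data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Christoffel--Minkowski problem, which prescribes the $k$-th elementary symmetric function $\sigma_k$ of the principal radii of a convex hypersurface in $\R^{n+1}$ as a function $f$ of the normal. For $k<n$ it is in general unsolvable, and the known expanding flow arguments require a convexity condition on $f$. The functional of these flows, however, always has a minimiser among convex bodies. For every nonzero $f\ge0$ of class $C^\alpha$ with vanishing first moments, we prove that the boundary of this minimiser is a $C^{2,\alpha}$ hypersurface of positive curvature which solves $\sigma_k=f$, outside a closed set of dimension at most $n-c(n)\alpha$. If $f$ is only bounded between two positive constants, the minimiser is strictly convex and has a $C^{1,\gamma}$ support function. We obtain corresponding results for the $L_p$ problem for all $p>1$, and for $1-k<p<1$ with even data. An example shows that the dimension estimate is sharp up to the constant $c(n)$.
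\end{abstract}

\maketitle

\section{Introduction}

Expanding flows of convex hypersurfaces by functions of the principal radii $\lambda_1,\dots,\lambda_n$ were studied by Urbas \cite{Urb} and by Chow and Tsai \cite{CT}. Andrews \cite{And} found monotone quantities for speeds which are weighted powers of $\sigma_k(\lambda)$. When the speed also contains a power of the support function $u$, the self-similar solutions satisfy an equation of the form
\begin{equation}\label{Lp}
\sigma_k(\nabla^2u+uI)=cfu^{p-1}\qquad\text{on }S^n.
\end{equation}
This is the $L_p$ Christoffel--Minkowski problem, and $p=1$ is the classical one.

For $k=n$ and $p=1$, Minkowski's variational method gives a solution for all positive data with vanishing first moments, and its regularity is well understood \cite{CY,Caf90,Caf91}. For $k<n$ there may be no convex solution, even if $f$ is smooth, positive and even \cite{Fir}. Guan and Ma \cite{GM}, see also \cite{STW}, obtained one when $f^{-1/k}$ is a support function. Hu, Ma and Shen \cite{HMS} treated $p\ge k+1$, and Guan and Xia \cite{GX} treated $1<p<k+1$ with even data. Proofs by expanding flows are due to Ivaki \cite{Iva} and Sheng and Yi \cite{SY} for $p\ge k+1$, and to Bryan, Ivaki and Scheuer \cite{BIS} for $p=1$. For $k<n$, all these results require $f^{-1/(k+p-1)}$ to be a support function.

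The normalised flows decrease $\int fu^p$ and preserve a quermassintegral. The corresponding minimisation over convex bodies makes sense with no condition on $f$. For $p=1$ it was suggested in \cite{BIS}, and it underlies the recent work of Xi \cite{Xi}, Mussnig and Ulivelli \cite{MU}, and Dare, Hug and Kiderlen \cite{DHK}, as well as that of Hu and Xiong described in \cite{DHK}. The minimiser is unique up to translation, and a dilate of it solves the Christoffel--Minkowski problem whenever a solution exists. For bounded $f$, Xi proved that it has interior points and an absolutely continuous $k$-th area measure; see \cite{DHK} for unbounded $f$. To our knowledge, neither strict convexity nor smoothness near any point was known for general data. This paper supplies a regularity theory.

Let $n\ge2$ and $1\le k\le n$. For a compact convex set $K\subset\R^{n+1}$, let $h_K$ be its support function, $u=h_K|_{S^n}$, and $W_u=\nabla^2u+uI$. Let $S_k(K)$ be its $k$-th area measure, normalised so that $dS_k(K)=\sigma_k(W_u)\,dx$ when $u\in C^2$, and put
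\[
V(K)=\frac1{k+1}\int_{S^n}h_K\,dS_k(K).
\]
Let $f\ge0$ be bounded and measurable, with
\begin{equation}\label{centred}
\int_{S^n}f\,dx>0,\qquad\int_{S^n}xf(x)\,dx=0.
\end{equation}
Following \cite{DHK}, we call $K$ a \emph{variational solution} with datum $f$ if $V(K)>0$ and
\begin{equation}\label{VS}
\int_{S^n}h_L\,dS_k(K)\le\int_{S^n}h_Lf\,dx
\end{equation}
for all compact convex $L$, with equality for $L=K$. Such a $K$ exists and is unique up to translation \cite{MU,DHK}. It is the suitably dilated minimiser of $V(K)^{-1/(k+1)}\int h_Kf\,dx$.

A point of $\partial K$ is \emph{regular} if $\partial K$ is a $C^2$ hypersurface with positive principal curvatures near it. The remaining points form a closed set $\Sigma$, the \emph{singular set}. Our main result is the following.

\begin{theorem}\label{main1}
Let $0<\alpha<1$, let $f\in C^\alpha(S^n)$ be nonnegative and satisfy \eqref{centred}, and let $K$ be the variational solution.
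\begin{itemize}
\item[(i)] The hypersurface $\partial K\setminus\Sigma$ is of class $C^{2,\alpha}$, and its principal radii and outer normal satisfy $\sigma_k(\lambda)=f(\nu)$. It is smooth if $f$ is smooth.
\item[(ii)] A point of $\partial K$ is regular if and only if it lies on a closed ball contained in $K$.
\item[(iii)] The upper Minkowski dimension of $\Sigma$, and hence its Hausdorff dimension, is at most $n-c\alpha$, where $c>0$ depends only on $n$.
\end{itemize}
\end{theorem}

The next result holds on all of $K$, including $\Sigma$, and needs no continuity of $f$. For $k=n$ it is due to Caffarelli \cite{Caf90,Caf91}.

\begin{theorem}\label{main2}
Let $f$ be measurable, satisfy \eqref{centred}, and obey $\Lambda^{-1}\le f\le\Lambda$. Then the variational solution $K$ is strictly convex. If $K$ is translated to contain the origin, then
\[
\|u\|_{C^{1,\gamma}(S^n)}\le C,\qquad C^{-1}dx\le dS_k(K)\le C\,dx,
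\]
where $\gamma>0$ and $C$ depend only on $n$ and $\Lambda$.
\end{theorem}

For $f>0$, let $\mathcal J_p(K)=(\int fh_K^p/\int f)^{1/p}$, understood as the geometric mean if $p=0$. For $p\ge k+1$ this is, up to normalisation and a renaming of $f$, the functional of the flows in \cite{Iva,SY}.

\begin{theorem}\label{main3}
Let $f$ be smooth and positive. Suppose that $p>1$, or that $1-k<p<1$ and $f$ is even. Then $\mathcal J_p$ attains its minimum among compact convex sets with $V=1$ which contain the origin, respectively are origin-symmetric. Every minimiser $K$ has interior points. Outside a closed set of upper Minkowski dimension less than $n$, its boundary is smooth, has positive curvature, and satisfies \eqref{Lp} with a constant $c>0$.

If $p\ge k+1$ or $p<1$, then the origin is interior to $K$, and the conclusions of Theorem \ref{main2} hold with constants depending on $K$, $f$ and $p$.
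\end{theorem}

The estimate in Theorem \ref{main1}(iii) is optimal apart from the value of $c$.

\begin{theorem}\label{main4}
Let $k<n$ and $0<\alpha<1$. There is a positive even $f\in C^\alpha(S^n)$ for which $\Sigma$ has Hausdorff dimension greater than $n-\alpha$. There is also a positive even $f\in C^\infty(S^n)$ for which $\Sigma$ has dimension $n-1$.
\end{theorem}

\begin{remark}
Theorem \ref{main1} does not say that $dS_k(K)=f\,dx$ on the whole sphere. If $f\,dx$ is not an area measure, the normals at points of $\Sigma$ fill a set of positive measure. For smooth positive $f$ we do not know whether $\dim\Sigma\le n-1$, or whether $u\in C^{1,1}$ when $1<k<n$.
\end{remark}

\begin{remark}
The main difficulty is that $K$ satisfies only the inequality \eqref{VS}, so regularity results for Hessian equations, such as \cite{CW,Lyu}, do not apply to it. The new step is Lemma \ref{pinch}. It shows that $K$ solves the equation in the viscosity sense, with an error controlled by the oscillation of the normal and of $f$.

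The other ideas have known sources. Testing with a convex hull goes back to Caffarelli and Lions; see \cite{MRZ}. The concavity of $A\mapsto\sigma_k(A^{-1})^{-1/k}$ is the structure behind \cite{ALL,GM,Xi}. We adapt Caffarelli's slicing of sections \cite{Caf90,Caf91} and his perturbation method \cite{Caf89}. The latter was used for partial regularity by De Philippis and Figalli \cite{DF}. Combining Savin's theorem \cite{Sav} with an integral estimate for third derivatives follows Armstrong, Silvestre and Smart \cite{ASS}.
\end{remark}

Section 2 fixes notation and derives a local minimality property. Section 3 contains the viscosity inequalities and an $\eps$-regularity lemma. Theorems \ref{main1}--\ref{main3} are proved in Section 4, and the examples are constructed in Section 5.

\section{Preliminary}

We use the following facts from \cite[Chapters 4, 5 and 7]{Sch}. The measure $S_k(K)$ is weakly continuous in $K$, and its restriction to an open set depends only on the values of $h_K$ there. The functional $V$ is a multiple of the $(k+1)$-st intrinsic volume, and $V(K)>0$ exactly when $\dim K\ge k+1$. Both $V$ and $K\mapsto h_K$ are valuations. With $K_t=(1-t)K+tL$,
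\begin{equation}\label{var}
\frac{d}{dt}V(K_t)=\int(h_L-h_K)\,dS_k(K_t).
\end{equation}
By weak continuity it follows that $\frac d{ds}V(L_s)=\int\partial_sh_{L_s}\,dS_k(L_s)$ whenever $s\mapsto h_{L_s}$ is a $C^1$ curve in $C(S^n)$. Minkowski's inequality and the monotonicity of mixed volumes give
\begin{gather}
\int h_L\,dS_k(K)\ge(k+1)V(K)^{\frac k{k+1}}V(L)^{\frac1{k+1}},\label{mink}\\
\int(h_L-h_K)\,dS_k(K)\le(k+1)\big(V(L)-V(K)\big)\quad\text{if }K\subset L.\label{mono}
\end{gather}

Let $\Gamma_k$ be G\aa rding's cone of symmetric matrices. On $\overline\Gamma_k$ the function $\sigma_k^{1/k}$ is increasing and superadditive. A $C^2$ function is \emph{admissible} if its Hessian lies in $\Gamma_k$. On positive definite matrices,
\[
G(A)=\sigma_k(A^{-1})^{-1/k}=\big(\sigma_n(A)/\sigma_{n-k}(A)\big)^{1/k}
\]
is increasing, concave and homogeneous of degree one. It tends to zero as $A$ tends to a singular matrix.

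Given $x\in S^n$, take coordinates $(\xi,z)\in x^\perp\times\R$ in which $x=(0,-1)$. We call this the \emph{chart at $x$}, and write $B_r$ for open balls in $x^\perp$. Let $D$ be the projection of $K$ to $x^\perp$, and set
\[
w(\xi)=\min\{z:(\xi,z)\in K\},\qquad v(y)=v_x(y)=h_K(x+y)\quad(y\in x^\perp),
\]
with $w=+\infty$ outside $D$. The convex functions $v$ and $w$ are Legendre transforms of each other. If $K$ has interior points, it coincides with the epigraph of $w$ near each point $(\xi,w(\xi))$ with $\xi\in\inter D$.

The outer normal corresponding to the slope $y$ is $\nu(y)=(y,-1)/\sqrt{1+|y|^2}$. The eigenvalues of $W_u$ at $\nu(y)$ are those of $\sqrt{1+|y|^2}\,(I+y\otimes y)D^2v(y)$. Hence
\begin{equation}\label{chart}
\sigma_k(D^2v)\le\sigma_k(W_u)\le(1+|y|^2)^{3k/2}\sigma_k(D^2v).
\end{equation}
For a graph with Hessian $A>0$, this applies with $D^2v=A^{-1}$.

\begin{lem}\label{local}
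Let $K$ be a variational solution and $L$ a compact convex set. If the support of $h_L-h_K$ lies in an open hemisphere, then
\[
\int(h_L-h_K)\,dS_k(L)\le V(L)-V(K)\le\int(h_L-h_K)f\,dx.
\]
\end{lem}

\begin{proof}
By \eqref{VS} and \eqref{var}, it is enough to show that $V(K_t)$ is concave on $[0,1]$. For this we may assume that $K$ and $L$ are smooth with positive curvature: average both support functions over rotations near the identity and add a small constant. Write $h_L-h_K=\phi=\ell\psi$, where $\ell$ is linear and positive on the support of $\phi$. The tensor $\sigma_k^{ij}$ of $K_t$ is positive and divergence free, and $W_\ell=0$. Therefore
\[
\frac{d^2}{dt^2}V(K_t)=\int\phi\,\sigma_k^{ij}(\phi_{ij}+\phi\delta_{ij})\,dx=-\int\ell^2\sigma_k^{ij}\psi_i\psi_j\,dx\le0.\qedhere
\]
\end{proof}

The first assertion of the next lemma is due to Xi \cite{Xi}; see also \cite{DHK}. We include a proof because \eqref{thin} is needed again.

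\begin{lem}\label{interior}
A variational solution with bounded datum has interior points. If $\Lambda^{-1}\le f\le\Lambda$, it lies between two concentric balls whose radii $r_0\le1\le R_0$ depend only on $n$ and $\Lambda$.
\end{lem}

\begin{proof}
Let $K$ be any compact convex set of dimension $d\in[k+1,n]$ with $0$ in its relative interior. Write $x=\omega\sin\theta+\omega'\cos\theta$, with unit vectors $\omega\in\operatorname{span}K$ and $\omega'\perp K$. For $0<\theta<\pi/2$,
\[
dS_k(K)=\sin^{d-1-k}\theta\,\cos^{n-d}\theta\,d\theta\,dS_k'(\omega)\,d\omega',
\]
where $S'_k\ne0$ is the area measure of $K$ within its span. This follows from the homogeneity of $h_K$ when $K$ is smooth in its span, and in general by approximation.

Take a unit vector $e\perp K$ and let $L_t=\conv(K\cup\{\pm te\})$. Then $h_{L_t}-h_K=(t|x\cdot e|-h_K)_+$, and $h_K$ is comparable to $\sin\theta$. For small $t$ we obtain
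\begin{equation}\label{thin}
\int(h_{L_t}-h_K)\,dS_k(K)\ge ct^{d+1-k}.
\end{equation}
Since $\int(h_{L_t}-h_K)f\le Ct^{d+1}$, such a $K$ cannot satisfy \eqref{VS}.

Now let $\Lambda^{-1}\le f\le\Lambda$ and $0\in K$. Taking a ball for $L$ in \eqref{VS} and \eqref{mink} gives $V(K)\le C$. Moreover
\[
c\diam K\le\int h_Kf=(k+1)V(K)\le C(\diam K)^{k+1}.
\]
Thus $\diam K\le C$ and $V(K)\ge c$. Condition \eqref{VS} is preserved under Hausdorff convergence of $K$ and weak$^*$ convergence of $f$. These bodies therefore form a compact family. Each has interior points, so their inradii are bounded below.
\end{proof}

\section{A priori estimates}

In this section $K$ is a variational solution with bounded datum $f$, and we work in a fixed chart. We begin with paraboloids that touch $\partial K$ from inside.

\begin{lem}\label{inside}
Let $q$ be a quadratic polynomial with $D^2q=A>0$, and let $w-q$ have a local maximum at $\xi_0\in\inter D$. If $f\le b$ almost everywhere near $x_0=\nu(Dq(\xi_0))$, then $\sigma_k(A^{-1})\le b$.
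\end{lem}

\begin{proof}
We may assume $\xi_0=0$ and $q(0)=w(0)$. Let $\ell$ be the affine part of $q$, and let $A'>A$. For small $s>0$ the ellipsoid
\[
E=\{(\xi,z):(z-\ell(\xi)-s)^2+sA'\xi\cdot\xi\le s^2\}
\]
lies above the graph of $\ell+\frac12A'\xi\cdot\xi$. It is therefore contained in $\inter K$ except for the point $(0,w(0))$, where its lower boundary has Hessian $A'$. Thus $h_E<h_K$ on $S^n\setminus\{x_0\}$.

Apply Lemma \ref{local} to $L=\conv(K\cup E_\eps)$, where $E_\eps=E+\eps x_0$. Since $h_L=\max(h_K,h_{E_\eps})$, we get
\[
\int(h_{E_\eps}-h_K)_+\big(\sigma_k(W_{h_E})-f\big)\,dx\le0.
\]
The support of the first factor shrinks to $x_0$ as $\eps\to0$. Hence $\sigma_k(W_{h_E})(x_0)\le b$. Now use \eqref{chart} and let $A'\to A$.
\end{proof}

A paraboloid touching from outside is harder to use, because cutting $K$ with it creates new ridges. We make the cut gradually and use the fact that the rate of change is comparable to a polynomial of bounded degree.

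\begin{lem}\label{pinch}
Let $U\subset D$ be open and convex, with $\partial w(U)\subset B_\theta$. Suppose $0<a\le f\le b$ almost everywhere on $\nu(B_\theta)$, and put
\[
\tau=\frac ab(1+\theta^2)^{-2n-1}.
\]
\begin{itemize}
\item[(i)] On each compact subset of $U$, the mollifications $w_\eps$ of $w$ satisfy $D^2w_\eps>0$ and $G(D^2w_\eps)\ge b^{-1/k}$ for small $\eps$.
\item[(ii)] If $q$ is a $C^2$ function and $w-q$ has a local minimum at a point $\xi_0\in U$ where $D^2q=A>0$, then
\[
\sigma_k(A^{-1})\ge b_*:=b\Big(1+C(n)\frac{1-\tau}{\tau^2}\Big)^{-k}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) By Aleksandrov's theorem, $w$ has a second order expansion at almost every point of $U$. If its Hessian there is $A$, Lemma \ref{inside} gives $G(A+tI)\ge b^{-1/k}$ for all $t>0$. Hence $A>0$ and $G(A)\ge b^{-1/k}$. The singular part of the measure $D^2w$ is nonnegative, so (i) follows from Jensen's inequality.

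(ii) After decreasing $A$ slightly, we may take $q$ quadratic and the minimum strict. Write $G(A)=b^{-1/k}(1+\eta)$. We may assume $\eta>0$, and must show that $\eta\le C(n)(1-\tau)\tau^{-2}$.

Choose a small closed ball $B\subset U$ about $\xi_0$ and a number $H>\max_Bw$ with $B\times\{H\}\subset\inter K$. Add a constant to $q$ so that $q>w$ at $\xi_0$ and $q<w$ on $\partial B$. For a convex function $g<H$ on $B$, write
\[
[g]=\{(\xi,z):\xi\in B,\ g(\xi)\le z\le H\}.
\]
The set $L=K\setminus\{(\xi,z):\xi\in B,\ z<q(\xi)\}$ is compact and convex. We have $L\cup[w]=K$ and $L\cap[w]=[\max(w,q)]$. By the valuation property,
\begin{equation}\label{valuation}
\begin{aligned}
V(K)-V(L)&=V([w])-V([\max(w,q)]),\\
h_K-h_L&=h_{[w]}-h_{[\max(w,q)]}.
\end{aligned}
\end{equation}

Let $\Theta$ be a smooth convex function with $\Theta=0$ on $(-\infty,0]$ and $\Theta'=1$ on $[\eps,\infty)$. Put
\[
\phi=\Theta(q-w_\eps),\qquad g_s=w_\eps+s\phi,\qquad0\le s\le1.
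\]
Then $g_0\to w$ and $g_1\to\max(w,q)$ uniformly on $B$ as $\eps\to0$. For small $\eps$ we have $g_s=w_\eps$ near $\partial B$, and
\[
D^2g_s\ge(1-s\Theta')D^2w_\eps+s\Theta'A>0.
\]
In particular $Dg_s(B)=Dw_\eps(B)\subset B_\theta$. By (i) and the concavity of $G$, we have $\sigma_k((D^2g_s)^{-1})\le b$ on $B$, and
\[
\sigma_k\big((D^2g_s)^{-1}\big)\le\frac b{1+s\eta}\qquad\text{where }q-w_\eps\ge\eps.
\]
On the rest of $B$ we have $\phi\le\eps$.

For $y=Dg_s(\xi)$, the envelope formula gives $\partial_sh_{[g_s]}(y,-1)=-\phi(\xi)$. In all other directions this derivative is zero. Hence
\[
-\partial_sh_{[g_s]}\,dx=(1+|Dg_s|^2)^{-\frac{n+2}2}\phi\det D^2g_s\,d\xi.
\]
Set $m_\eps(s)=\int_B\phi\det D^2g_s\,d\xi$. Using \eqref{chart} and $\int_B\det D^2g_s\le|B_\theta|$, we obtain
\begin{align*}
\int(h_{[g_0]}-h_{[g_1]})f\,dx&\ge a(1+\theta^2)^{-\frac{n+2}2}\int_0^1m_\eps\,ds,\\
V([g_0])-V([g_1])&\le b(1+\theta^2)^{\frac{3k}2}\Big(\int_0^1\frac{m_\eps(s)}{1+s\eta}\,ds+\eps|B_\theta|\Big).
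\end{align*}

The $m_\eps$ are polynomials of degree at most $n$, nonnegative and uniformly bounded on $[0,1]$. A subsequence converges to a polynomial $m$, and $\int_0^1m\ge\int(h_K-h_L)\,dx>0$. The function $h_K-h_L$ is supported in $\nu(\overline B_\theta)$, so Lemma \ref{local} gives $\int(h_K-h_L)f\le V(K)-V(L)$. Together with \eqref{valuation}, this yields
\begin{equation}\label{poly}
\tau\int_0^1m\,ds\le\int_0^1\frac{m(s)}{1+s\eta}\,ds.
\end{equation}

Norms on polynomials of degree at most $n$ are equivalent, so $\max_{[0,1]}m\le C_n\int_0^1s\,m\,ds$. Since $1+s\eta\ge2\sqrt{s\eta}$, \eqref{poly} implies $\tau\le C_n\eta^{-1/2}$. It also implies
\[
(1-\tau)\int_0^1m\,ds\ge\frac\eta{1+\eta}\int_0^1s\,m\,ds\ge\frac\eta{C_n(1+\eta)}\int_0^1m\,ds.
\]
Therefore $\eta\le C_n(1-\tau)(1+C_n^2\tau^{-2})$, as required.
\end{proof}

\begin{cor}\label{visc}
Under the assumptions of Lemma \ref{pinch}, let $\Omega$ be open with $\partial v(\Omega)\subset U$. Let $y_0\in\Omega$ and $\psi\in C^2(\Omega)$.
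\begin{itemize}
\item[(i)] If $v-\psi$ has a local minimum at $y_0$ and $D^2\psi(y_0)\in\Gamma_k$, then $\sigma_k(D^2\psi(y_0))\le b$.
\item[(ii)] If $v-\psi$ has a local maximum at $y_0$, then $D^2\psi(y_0)\ge0$ and $\sigma_k(D^2\psi(y_0))\ge b_*$.
\end{itemize}
\end{cor}

\begin{proof}
(i) Choose a compact convex set $U'\subset U$ whose interior contains $\partial v(y_0)$, and let $v_\eps(y)=\max_{U'}(\xi\cdot y-w_\eps(\xi))$. For $y$ near $y_0$ and small $\eps$, the maximum is attained in the interior. So near $y_0$ the functions $v_\eps$ are smooth, converge uniformly to $v$, and satisfy $\sigma_k(D^2v_\eps)\le b$. Subtracting $|y-y_0|^4$ from $\psi$ makes the minimum strict. Then $D^2\psi\le D^2v_\eps$ at points tending to $y_0$, and (i) follows.

(ii) Convexity gives $D^2\psi(y_0)\ge0$ and $\xi_0:=D\psi(y_0)\in\partial v(y_0)$. Let $A^{-1}=D^2\psi(y_0)+tI$ with $t>0$. Insert $y=y_0+A(\xi-\xi_0)$ into $w(\xi)\ge\xi\cdot y-v(y)$. This shows that a quadratic polynomial with Hessian $A$ touches $w$ locally from below at $\xi_0$. Apply Lemma \ref{pinch}(ii) and let $t\to0$.
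\end{proof}

Next we estimate the caps of $K$. For a matrix $Q>0$, write
\[
E(\xi_0,Q)=\{\xi:Q^{-1}(\xi-\xi_0)\cdot(\xi-\xi_0)\le1\}.
\]

\begin{lem}\label{caps}
Let $\ell$ be affine, $S=\{w\le\ell\}$ and $t=\max(\ell-w)>0$.
\begin{itemize}
\item[(i)] If $f\le\Lambda$ and $E(\xi_0,Q)\subset S$, then $\sigma_k(Q)\le\Lambda(4t)^k$.
\item[(ii)] If $\Lambda^{-1}\le f\le\Lambda$, $S\subset E(\xi_0,Q)$, $|D\ell|\le1$ and $Q\ge\mu t^2I$, then $\sigma_k(Q)\ge c(n,\Lambda,\mu)\,t^k$.
\end{itemize}
\end{lem}

\begin{proof}
Write $E=E(\xi_0,Q)=\{g\le1\}$, with $g$ the quadratic function above.

(i) Shrinking $E$ slightly, we may assume $E\subset\inter D$. Let $q=\ell-t+2tg$. Then $w-q\ge0$ at $\xi_0$ and $w-q<0$ on $\partial E$. Apply Lemma \ref{inside} at an interior maximum.

(ii) Enlarging $E$ slightly, we may assume $S\subset\inter E$. Let $q=\ell+\frac t2(g-1)$. The minimum of $w-q$ over $E$ is negative, so it is attained in $S$. A vertical translate of the graph of $q$ thus touches $K$ locally from outside at a point $X$, with slope at most $1+\mu^{-1/2}$. By \eqref{chart}, its principal radii at $X$ satisfy $\sigma_k(\lambda)\le C\sigma_k(Q/t)$.

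Let $X_*$ be the centre of the balls in Lemma \ref{interior}. Pass to the chart at $(X-X_*)/|X-X_*|$ with origin $X$. There Lemma \ref{pinch} applies with $U=B_{r_0/2}$ and $\theta=5R_0/r_0$. The normal of the paraboloid at $X$ is a normal of $K$, so the paraboloid is locally a graph in this chart too. Lemma \ref{pinch}(ii) and \eqref{chart} give $\sigma_k(\lambda)\ge c(n,\Lambda)$.
\end{proof}

For the rest of this section, $f\in C^\alpha(S^n)$ with $0<\alpha\le\frac12$. The dimension estimate requires polynomial control of the constants, so we adopt the following convention. The parameter $M$ is at least $M_0$, where $M_0$ is large and may depend on $n,\alpha,f$ and $K$. The exponents $N,N_0,N_1,\dots$ depend only on $n$. We write $A\lesssim B$ if $A\le M^NB$. We call a quantity \emph{small} if it is at most $M^{-N}$, with $N$ as large as the argument requires.

\begin{lem}\label{approx}
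Work in the chart at $x$, where $f(x)\ge1/M$. Let $r,r'>0$ with $r^\alpha$ small. Suppose there is an open convex set $U\subset D$ with $\partial v(B_{r'})\subset U$ and $\partial w(U)\subset B_r$. Then there is an admissible $\bar v\in C^\infty(\overline B_{r'})$ with
\[
\sigma_k(D^2\bar v)=f(x),\qquad|v-\bar v|\lesssim r^\alpha r'^2.
\]
\end{lem}

\begin{proof}
Apply Corollary \ref{visc} with $\theta=r$, $a=f(x)-Cr^\alpha$ and $b=f(x)+Cr^\alpha$. Then $1-\tau\lesssim r^\alpha$. So, with $\beta=f(x)^{1/k}$, there is $0<\delta\lesssim r^\alpha$ such that $\beta-\delta\le b_*^{1/k}\le b^{1/k}\le\beta+\delta$.

By \cite{CNS}, the equation $\sigma_k(D^2\bar v)=f(x)$ has a smooth admissible solution in a ball for any smooth boundary values. Choose them within $\delta r'^2$ of $v$, and let $\psi_\pm=\bar v\pm\delta(|y|^2-r'^2)$. Since $\sigma_k^{1/k}(D^2\psi_+)\ge\beta+2\delta$, the function $v-\psi_+$ has no interior minimum. At an interior maximum of $v-\psi_-$ we would have
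\[
\beta=\sigma_k^{1/k}(D^2\psi_-+2\delta I)\ge b_*^{1/k}+2\delta>\beta.
\]
Hence $|v-\bar v|\le2\delta r'^2$.
\end{proof}

\begin{lem}\label{savin}
Let $P$ be a quadratic polynomial with $M^{-1}I\le D^2P\le MI$. Let $\bar v\in C^\infty(B_1)$ be admissible with $\sigma_k(D^2\bar v)=\sigma_k(D^2P)$. If $|\bar v-P|\le\eps$ and $\eps$ is small, then $\|\bar v-P\|_{C^3(B_{1/2})}\lesssim\eps$.
\end{lem}

\begin{proof}
We use the following case of Savin's theorem \cite{Sav}. Let $F$ be a continuous nondecreasing function of symmetric matrices with $F(0)=0$. Suppose that on $\{|Z|\le1\}$ it is smooth, with $\frac12I\le DF\le2I$ and $|D^2F|+|D^3F|\le1$. Then solutions of $F(D^2\zeta)=0$ in $B_1$ with $|\zeta|\le c(n)$ have a universal interior H\"older estimate for $D^2\zeta$. Schauder estimates for the equation and its derivative then give $\|\zeta\|_{C^3(B_{1/4})}\le C(n)\sup|\zeta|$.

Let $A=D^2P$ and
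\[
F_0(Z)=\max\{t:A+Z-tI\in\Gamma_k,\ \sigma_k(A+Z-tI)\ge\sigma_k(A)\}.
\]
This function is Lipschitz and nondecreasing, $|F_0(Z)|\le|Z|$, and $F_0(D^2(\bar v-P))=0$. For $|Z|\le1/(4M)$, differentiate the identity $\sigma_k(A+Z-F_0(Z)I)=\sigma_k(A)$. It follows that the derivatives of $F_0$ up to order three are $\lesssim1$, and that $T=DF_0(0)^{1/2}$ satisfies $M^{-N}I\le T\le I$.

If $\mu$ is a suitable negative power of $M$, then $F(Z)=\mu^{-1}F_0(\mu T^{-1}ZT^{-1})$ has $DF(0)=I$ and meets the above assumptions. Apply the estimate to $\zeta(z)=4\mu^{-1}(\bar v-P)(y+Tz/2)$ for each $y\in B_{1/2}$.
\end{proof}

The next observation allows us to change charts.

\begin{lem}\label{change}
Let $|y_1|,r\le\frac1{10}$. Suppose $|v_x-P|\le\eps r^2$ on $B_r(y_1)$ for a quadratic polynomial $P$, and let $x_1=\nu(y_1)$. Then there is a quadratic polynomial $P_1$ on $x_1^\perp$ with
\[
|v_{x_1}-P_1|\le C(\eps+r|D^2P|)r^2\quad\text{on }B_{r/2}.
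\]
If $D^2P>0$, the eigenvalues of $D^2P_1$ are within a factor $2$ of those of $D^2P$.
\end{lem}

\begin{proof}
For $z\in x_1^\perp$ put $\beta(z)=(x_1+z)\cdot x$ and $Jz=z-(z\cdot x)(x+y_1)$. By homogeneity, $v_{x_1}(z)=\beta(z)\,v_x(y_1+Jz/\beta(z))$. For $|z|\le r/2$ we have $|\beta(z)-1|\le\frac1{50}$ and $|z|\le|Jz|\le\frac{51}{50}|z|$. Replacing $v_x$ by $P$ gives an affine function of $z$ plus $D^2P(Jz,Jz)/(2\beta(z))$. Define $P_1$ by replacing $\beta(z)$ with $\beta(0)$ in this last term.
\end{proof}

We say that $K$ is \emph{$(M,\eps,r)$-flat at $x$} if there is a quadratic polynomial $P$ with $M^{-1}I\le D^2P\le MI$ and $|v_x-P|\le\eps r^2$ on $\overline B_r$.

\begin{lem}\label{epsreg}
There is $N_0=N_0(n)$ with the following property. Suppose that $f(x)\ge1/M$ and that $K$ is $(M,\eps,r)$-flat at $x$, with $\eps+r^\alpha\le M^{-N_0}$. Then near $x$ we have $u\in C^{2,\alpha}$, $W_u>0$ and $\sigma_k(W_u)=f$. Moreover,
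\[
\dist(Dh_K(x),\Sigma)\ge M^{-3}r.
\]
\end{lem}

\begin{proof}
\emph{Step 1: improvement of flatness.} Suppose $K$ is $(2M,\eps,r)$-flat at $x$ with polynomial $P$, and that $\eps+r^\alpha$ is small. Let $U=DP(B_{3r/4})$. If $\xi=DP(y_1)\in U$, then the values of $v(y)-\xi\cdot y$ on $\partial B_r$ exceed its value at $y_1$ by at least $r^2/(64M)-2\eps r^2>0$. Hence $\xi\in D$ and $\partial w(\xi)\subset B_r$.

If $|y|<r/2$ and $\xi\in\partial v(y)$, then $(\xi-DP(y))\cdot z\le2\eps r^2+M|z|^2$ for $|z|\le r/2$. Taking $|z|=r\sqrt{\eps/M}$ gives $|\xi-DP(y)|\le3r\sqrt{M\eps}$, so $\xi\in U$.

Lemma \ref{approx} now provides $\bar v$ on $B_{r/2}$ with $|v-\bar v|\lesssim r^{2+\alpha}$. Thus $|\bar v-P|\le er^2$ with $0<e\lesssim\eps+r^\alpha$. The function $\bar v-P-9e|y|^2$ has an interior maximum, and $\bar v-P+9e|y|^2$ has an interior minimum. Therefore
\[
\sigma_k(D^2P-18eI)\le f(x)\le\sigma_k(D^2P+18eI).
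\]
So we can arrange $\sigma_k(D^2P)=f(x)$ by multiplying the quadratic part of $P$ by a factor whose distance from $1$ is $\lesssim e$.

Rescale and apply Lemma \ref{savin}. The second order Taylor polynomial $P'$ of $\bar v$ at $0$ satisfies $\sigma_k(D^2P')=f(x)$ and, for $0<\rho\le\frac14$,
\begin{equation}\label{step}
\begin{gathered}
|D^2P'-D^2P|\le M^{N_1}(\eps+r^\alpha),\\
|v-P'|\le M^{N_1}(\rho^3\eps+r^\alpha)r^2\quad\text{on }B_{\rho r}.
\end{gathered}
\end{equation}

\emph{Step 2: iteration.} Take $\rho=(2M^{N_1})^{-2}$, so that $M^{N_1}\rho\le\frac12\rho^\alpha$. Put
\[
\eps_0=\eps+2M^{N_1}\rho^{-3}r^\alpha.
\]
This is small if $N_0$ is large, and $\rho^\alpha\le\frac12$ if $M_0$ is large. By \eqref{step} and induction, $K$ is $(2M,\eps_0\rho^{j\alpha},\rho^jr)$-flat at $x$ for every $j$. Indeed, the total change of the Hessians is at most $4M^{N_1}\eps_0\le1/(2M)$. The polynomials converge to a polynomial $P_x$ with
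\[
|v_x-P_x|\le C(M,r,\alpha)|y|^{2+\alpha}\ \text{ on }B_r,\qquad\sigma_k(D^2P_x)=f(x),
\]
and $D^2P_x\ge(2M)^{-1}I$.

\emph{Step 3: nearby normals.} Let $x_1\in\nu(B_{r/4})$. By Lemma \ref{change}, $K$ is $(2M,C\eps+CMr,r/4)$-flat at $x_1$, and $f(x_1)\ge1/(2M)$. After increasing $N_0$, Step 2 applies at every such $x_1$ with uniform constants. So $v$ has a quadratic expansion at every point of $B_{r/4}$, with a uniform remainder of order $2+\alpha$. Hence $v\in C^{2,\alpha}_{\rm loc}(B_{r/4})$ and $D^2v\ge cM^{-1}I$ there, and $\sigma_k(W_u)=f$ on $\nu(B_{r/4})$.

The graph of $w$ over $Dv(B_{r/8})$ is thus an open subset of $\partial K\setminus\Sigma$. It contains $Dh_K(x)$, and its relative boundary is at distance at least $cr/M$ from that point. Intrinsic and Euclidean distances on $\partial K$ are comparable, with a constant depending on $K$. The last assertion follows.
\end{proof}

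\section{Proof of Theorem \ref{main1}, Theorem \ref{main2} and Theorem \ref{main3}}

We need two known estimates for smooth admissible solutions of $\sigma_k(D^2\bar v)=1$. The first is the interior gradient estimate $|D\bar v(0)|\le C(n)R^{-1}\operatorname{osc}_{B_R}\bar v$ of \cite{Tru}. The second is the Pogorelov type estimate of Chou and Wang \cite{CW}: if $\Omega\subset B_1$ is a domain, $\bar v=0$ on $\partial\Omega$ and $|D\bar v|\le1$, then $|\bar v|^4|D^2\bar v|\le C(n)$ in $\Omega$. By the scaling $\bar v\mapsto L^{-2}\bar v(L\,\cdot)$, the bound becomes $C(n)L^8$ if $|D\bar v|\le L$ with $L\ge1$.

\begin{proof}[Proof of Theorem \ref{main1}]
We may replace $\alpha$ by $\alpha/2$ and so assume $\alpha\le\frac12$. Once the equation holds classically with H\"older second derivatives, Schauder theory restores the original exponent, and gives smoothness when $f$ is smooth.

Let $R_M$ be the set of points of $\partial K$ that lie on a closed ball of radius $1/M$ contained in $K$. Every regular point belongs to some $R_M$. We recall McMullen's estimate \cite{McM}
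\begin{equation}\label{mcm}
\H^n(\partial K\setminus R_M)\le C(K)/M.
\end{equation}
To see it, let $K'$ be the set of centres of the balls of radius $1/M$ in $K$. It contains a translate of $(1-C/M)K$. The nearest point map to $K'$ is $1$-Lipschitz and sends $R_M$ onto $\partial K'$. So $\H^n(R_M)\ge(1-C/M)^n\H^n(\partial K)$.

\emph{Step 1: quadratic growth.} Let $X\in R_M$ have normal $x$. Use the chart at $x$ with origin $X$, and put $M_1=M^{n+1}$. Then $0\le w\le M|\xi|^2$ for $|\xi|\le1/M$. Lemma \ref{inside} gives $f(x)\ge(2M)^{-k}\ge1/M_1$.

For $0<t\le1/M$, John's theorem gives $E(\xi_0,Q)\subset\{w\le t\}\subset E(\xi_0,n^2Q)$. Since $\{w\le t\}$ contains $B_{\sqrt{t/M}}$, we have $Q\ge t(n^2M)^{-1}I$. By Lemma \ref{caps}(i), the largest eigenvalue of $Q$ is at most $CM^{k-1}t$. As $D$ is bounded, it follows that $w\ge|\xi|^2/M_1$ everywhere. Taking Legendre transforms,
\begin{equation}\label{growth}
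M_1^{-1}|y|^2\le v(y)\le M_1|y|^2\qquad\text{for }|y|\le2.
\end{equation}
By convexity, $|\partial v(y)|\le4M_1|y|$ for $|y|\le1$, and $|\partial w(\xi)|\le4M|\xi|$ for $|\xi|\le1/(2M)$. In particular, if $x'$ is a unit normal at a point $X'\in\partial K$, then
\begin{equation}\label{lip}
|X'-X|\lesssim|x'-x|.
\end{equation}

We shall also use the following consequence of \eqref{growth}, obtained by taking second differences at $0$.
\begin{itemize}
\item[$(*)$] If $r\le1$, $\eps$ is small, and $|v-P|\le\eps r^2$ on $B_r$ for some quadratic polynomial $P$, then $K$ is $(3M_1,\eps,r)$-flat at $x$.
\end{itemize}

\emph{Step 2: comparison with an exact solution.} Let $r^\alpha$ be small and $v^r(y)=r^{-2}v(ry)$. With $U=B_{5M_1r}$ we have $\partial v(B_r)\subset U$ and $\partial w(U)\subset B_{20MM_1r}$. Lemma \ref{approx} gives an admissible $\bar v$ on $B_1$ with
\begin{equation}\label{close}
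\sigma_k(D^2\bar v)=f(x),\qquad|v^r-\bar v|\lesssim r^\alpha.
\end{equation}
Let $\kappa=1/(24M_1)$. By \eqref{growth}, the set $\{\bar v<1/(8M_1)\}$ lies in $B_{1/2}$, and $\bar v\le1/(16M_1)$ on $B_{4\kappa}$. Apply the two estimates quoted above to $f(x)^{-1/k}(\bar v-1/(8M_1))$. We obtain
\begin{equation}\label{C2}
|D^2\bar v|\lesssim1\qquad\text{on }B_{4\kappa}.
\end{equation}

\emph{Step 3: proof of (i) and (ii).} By \eqref{C2}, the Evans--Krylov theorem and Schauder estimates, $|D^3\bar v|\le C(M)$ on $B_\kappa$, independently of $r$. So the Taylor polynomial $P$ of $\bar v$ at $0$ satisfies $|v^r-P|\le C(M)(s^3+r^\alpha)$ on $B_s$ for $s\le\kappa$. Choose first $s$ and then $r$ sufficiently close to zero. By $(*)$, Lemma \ref{epsreg} applies at $x$, at scale $sr$ and with $3M_1$ in place of $M$. Thus $X$ is regular and the equation holds near it. This proves (i) and (ii).

The constant $C(M)$ here need not be polynomial in $M$. For (iii) we replace it by an integral estimate.

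\emph{Step 4: third derivatives.} We claim that
\begin{equation}\label{W32}
\int_{B_{2\kappa}}|D^3\bar v|^2\lesssim1.
\end{equation}
For $k=1$ this follows from \eqref{C2}, because $D^2\bar v$ is harmonic.

Let $k\ge2$, $A\in\Gamma_k$, and let $Z$ be symmetric. By G\aa rding's theorem, $\sigma_k(A+tZ)=\sigma_k(A)\prod_{j=1}^k(1+t\mu_j)$ with real $\mu_j$. Hence $A\pm tZ\in\Gamma_k\subset\Gamma_2$ whenever $t^2\sum\mu_j^2<1$. On $\Gamma_2$ the Euclidean norm is at most the trace, so $|tZ|\le\tr A$ for these $t$. Therefore
\[
-\frac{d^2}{dt^2}\Big|_{t=0}\log\sigma_k(A+tZ)=\sum\mu_j^2\ge\frac{|Z|^2}{(\tr A)^2}.
\]
Differentiating $\log\sigma_k(D^2\bar v)=\log f(x)$ twice now gives
\[
\sigma_k^{ij}(\Delta\bar v)_{ij}\ge f(x)\frac{|D^3\bar v|^2}{(\Delta\bar v)^2}.
\]
Multiply by a cutoff function supported in $B_{4\kappa}$ and integrate by parts twice. Since $\sigma_k^{ij}$ is divergence free, \eqref{C2} yields \eqref{W32}.

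\emph{Step 5: proof of (iii).} Take $s=M^{-N_2}$ and $r=s^{3/\alpha}$, with $N_2$ large. None of the implicit exponents below depends on $N_2$. Call $y\in B_\kappa$ \emph{bad} if
\[
\int_{B_s(y)}|D^3\bar v|^2>s^{n-1},
\]
and \emph{good} otherwise. By \eqref{W32}, the bad points are covered by $\lesssim s^{1-n}$ balls of radius $2s$. By \eqref{lip}, the points of $R_M$ with normal $\nu(ry)$, for $y$ in one of these balls, form a set of diameter $\lesssim sr$. Hence the points of $R_M$ corresponding to bad $y$ have total measure $\lesssim sr^n$.

Now let $y$ be good. Choose the quadratic polynomial $P$ for which $\bar v-P$ and its first and second derivatives have mean zero on $B_s(y)$, and let $\zeta(z)=s^{-2}(\bar v-P)(y+sz)$. Poincar\'e's inequality gives $\|\zeta\|_{L^2(B_1)}\le Cs^{1/2}$, while $|D^2\zeta|+|D^2P|\lesssim1$. By interpolation, $|\zeta|\lesssim s^{2/(n+4)}$. Since $r^\alpha=s^3$, \eqref{close} yields
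\[
|v^r-P|\lesssim s^{2/(n+4)}s^2\qquad\text{on }B_s(y).
\]
Suppose that $x_1=\nu(ry)$ is the normal at a point $X_1\in R_M$. Apply Lemma \ref{change}, and then $(*)$ at $X_1$. It follows that $K$ is $(3M_1,\eps,sr/2)$-flat at $x_1$, with $\eps\lesssim s^{2/(n+4)}$. For large $N_2$, Lemma \ref{epsreg} gives
\[
\dist(X_1,\Sigma)\ge(3M_1)^{-3}sr/2.
\]

The set of normals at points of $R_M$ is covered by $C(\kappa r)^{-n}$ caps $\nu(B_{\kappa r})$ centred at such normals. Apply the preceding argument in each cap. The exceptional points have total measure $\lesssim s$, which is at most $1/M$ for large $N_2$. Fix such an $N_2$. Then $(3M_1)^{-3}sr/2\ge M^{-N_3/\alpha}$ for some $N_3=N_3(n)$. With \eqref{mcm} we conclude that
\[
\H^n\big(\{X\in\partial K:\dist(X,\Sigma)<d\}\big)\le Cd^{\alpha/N_3},\qquad d=M^{-N_3/\alpha},
\]
for all $M\ge M_0$. As $\partial K$ is a compact Lipschitz hypersurface, a $d$-separated subset of $\Sigma$ has at most $Cd^{\alpha/N_3-n}$ points. This proves (iii).
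\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Constants now depend only on $n$ and $\Lambda$. Let $x$ be a normal at $X\in\partial K$, and use the chart at $x$ with origin $X$. Fix a unit vector $e\in x^\perp$ and set
\[
a(t)=\max\{\xi\cdot e:w(\xi)\le t\}.
\]
We claim that there is $\eps=\eps(n,\Lambda)\in(0,\frac14)$ such that
\begin{equation}\label{decay}
a(t/2)\le\max\{(1-\eps)a(t),\ \sqrt t/\eps\}\qquad\text{for }0<t\le1.
\end{equation}

Suppose this fails. Then $a=a(t)\ge\sqrt t/\eps$, and there is $\xi_1$ with $w(\xi_1)\le t/2$ and $\xi_1\cdot e>(1-\eps)a$. Let
\[
\ell(\xi)=\frac t{4\eps a}\big(\xi\cdot e-(1-4\eps)a\big),\qquad S=\{w\le\ell\}.
\]
Then $|D\ell|\le1$ and $(\ell-w)(\xi_1)\ge t/4$. The set $S$ contains no point $\xi_2$ with $\xi_2\cdot e>a$. Otherwise $w<\ell=t$ at the point of $[\xi_1,\xi_2)$ where $\xi\cdot e=a$, so $w<t$ slightly beyond it, contrary to the definition of $a$. Since $w\ge0$, we find
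\[
S\subset\{w\le t\}\cap\{(1-4\eps)a\le\xi\cdot e\le a\},\qquad t/4\le\max(\ell-w)\le t.
\]

Choose $Q$ with $E(\xi_0,Q)\subset\{w\le t\}\subset E(\xi_0,n^2Q)$. Then $Qe\cdot e\ge(a/2n)^2$. By Lemma \ref{interior} and convexity, $\{w\le t\}$ contains a ball of radius $ct$, so $Q\ge ct^2I$. Lemma \ref{caps}(i) and Maclaurin's inequality give $\sigma_k(Q)\le Ct^k$ and $\sigma_{k+1}(Q)\le Ct^{k+1}$, where $\sigma_{n+1}=0$. Put
\[
Q'=\Big(Q^{-1}+\frac{e\otimes e}{\eps^2a^2}\Big)^{-1}=Q-\frac{Qe\otimes Qe}{\eps^2a^2+Qe\cdot e}.
\]
Then $S\subset E(\xi_1,(4n^2+16)Q')$, and $Q'\ge ct^2I$ with $c$ independent of $\eps$. Let $q_i$ be the eigenvalues of $Q$, and let $\sigma_k(q|i)$ denote $\sigma_k$ with $q_i$ omitted. In an eigenbasis of $Q$,
\[
\sigma_k(Q')=\frac{\eps^2a^2\sigma_k(Q)+\sum_ie_i^2q_i\sigma_k(q|i)}{\eps^2a^2+Qe\cdot e}
\le\frac{\eps^2a^2\sigma_k(Q)+\sigma_{k+1}(Q)}{Qe\cdot e}\le C\eps^2t^k.
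\]
This contradicts Lemma \ref{caps}(ii) if $\eps$ is close enough to zero, and proves \eqref{decay}.

Iterating \eqref{decay} from $a(1)\le2R_0$ gives $a(t)\le Ct^\beta$, where $2^{-\beta}=1-\eps$. Let $x'$ be a normal at $X'\in\partial K$. The height of $X'$ in our chart is
\[
t=(X-X')\cdot x\le(X-X')\cdot(x-x').
\]
Since $e$ was arbitrary, $|X-X'|\le Ct^\beta\le C(|X-X'|\,|x-x'|)^\beta$. Hence $K$ is strictly convex, and $Dh_K$ is H\"older continuous on $S^n$ with exponent $\gamma=\beta/(1-\beta)$.

It remains to bound $S_k(K)$. Given a normal $x$, take $X=Dh_K(x)$ and use the second chart in the proof of Lemma \ref{caps}(ii). As $Dh_K$ is continuous, Corollary \ref{visc} applies near the slope corresponding to $x$. The functions $v_\eps$ in its proof represent the support functions of the bodies $\{\xi\in U',\ w_\eps\le z\le H\}$, with $H$ large. These bodies converge to a body whose support function equals $h_K$ near $x$. Since $\sigma_k(D^2v_\eps)\le\Lambda$, \eqref{chart} and weak continuity give $dS_k(K)\le C\,dx$ near $x$.

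The density of $S_k(K)$ is $\sigma_k(W_u)$, computed from the Aleksandrov second derivatives of $u$ \cite{Hug}. It is bounded below by Corollary \ref{visc}(ii) and \eqref{chart}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We show that minimisers exist, and that each is a variational solution with the H\"older continuous datum
\[
\tilde f=cfu^{p-1},\qquad c=(k+1)\Big/\int fu^p\,dx.
\]
Then Lemma \ref{interior} and Theorem \ref{main1} apply. At the normal of a regular point we have $\tilde f=\sigma_k(W_u)>0$. Hence $u>0$ there, and Schauder theory gives smoothness. If the origin is interior to $K$, Theorem \ref{main2} applies as well.

\emph{Case 1: $p>1$.} Since $\mathcal J_p(K)\ge C^{-1}\diam K$ when $0\in K$, a minimiser exists. For any $L$, the convex hull of $K+tL$ and the origin has support function $(u+th_L)_+$. Hence
\[
\int f(u+th_L)_+^p\ge V(K+tL)^{\frac p{k+1}}\int fu^p\qquad(t\ge0).
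\]
Differentiating at $t=0$ gives \eqref{VS} for $\tilde f$, with equality for $L=K$. Taking points for $L$ gives \eqref{centred}.

Let $p\ge k+1$ and suppose $0\in\partial K$. Choose a chart with $0\in\inter D$ and $w(0)=0$. As $s\to0$, the functions $s^{-1}w(s\xi)$ converge locally uniformly to a convex function $w_0$ which is homogeneous of degree one. Take a point $\xi_0\ne0$ where $w_0$ is twice differentiable. Its Hessian $A_0$ there is singular.

For $A=A_0+tI$ with $t>0$, there is a quadratic $q$ with Hessian $A$ such that $w_0-q$ has a strict local maximum at $\xi_0$. For $s$ close to zero, a paraboloid with Hessian $A/s$ therefore touches $w$ from above at a point $X$ with $|X|\le Cs$. At its normal we have $u\le Cs$, so $\tilde f\le Cs^k$. Lemma \ref{inside} gives $\sigma_k(A^{-1})\le C$, with $C$ independent of $t$. This is impossible as $t\to0$. Thus the origin is interior.

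\emph{Case 2: $1-k<p<1$.} Let $K$ be origin-symmetric with $V(K)=1$, and let $a_1\ge a_2\ge\cdots$ be the semiaxes of its John ellipsoid. Then $a_1\cdots a_{k+1}$ is comparable to $1$. In the corresponding coordinates, $h_K\ge\prod_{i\le k}(a_i|x_i|)^{1/k}$. Since $p>-k$, this gives $\mathcal J_p(K)\ge C^{-1}(a_1\cdots a_k)^{1/k}$.

Along a minimising sequence, $a_{k+1}$ is therefore bounded below and $a_1$ is bounded above. In particular $\int h_K^{-k}$ is bounded, so $h_K^p$, or $\log h_K$ if $p=0$, is uniformly integrable. A subsequence thus converges to a minimiser $K$.

Suppose a minimiser has dimension $d\le n$, and take $L_t$ as in \eqref{thin}. By \eqref{mono}, $V(L_t)\ge1+C^{-1}t^{d+1-k}$. On the other hand,
\[
\int_{S^n}\int_{h_K}^{h_{L_t}}s^{p-1}\,ds\,dx\le\int_0^ts^{p-1}|\{h_K<s\}|\,ds\le Ct^{d+p},
\]
so $\mathcal J_p(L_t)\le(1+Ct^{d+p})\mathcal J_p(K)$. As $p>1-k$, a dilate of $L_t$ contradicts minimality. Hence $K$ has interior points and $u>0$. Differentiating along $K+tL$ gives \eqref{VS} for symmetric $L$. It then holds for all $L$, because $S_k(K)$ and $\tilde f$ are even.
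\end{proof}

\section{Proof of Theorem \ref{main4}}

Let $\varrho\ge0$ be an even $\pi$-periodic function of class $C^\alpha$ which is a positive constant near $0$ and near $\pi/2$. There is a closed convex plane curve, symmetric in both coordinate axes, whose radius of curvature at normal angle $\theta$ is $\varrho(\theta)$. Rotate it in $\R^{n+1}$ about the axis $\theta=0$. The resulting body $K$ has a $C^{2,\alpha}$ support function. For $0<\theta\le\pi/2$, its principal radii are $\varrho(\theta)$ and
\[
\mu(\theta)=\frac1{\sin\theta}\int_0^\theta\varrho(s)\cos s\,ds>0,
\]
the latter with multiplicity $n-1$. Since $k<n$, the function
\[
f=\binom{n-1}k\mu^k+\binom{n-1}{k-1}\varrho\mu^{k-1}
\]
is positive, even and of class $C^\alpha$. We have $dS_k(K)=f\,dx$, so $K$ is the variational solution. Its singular set consists of the parallel $(n-1)$-spheres on which $\varrho=0$.

If $\varrho$ is smooth and $\pi/4$ is its only zero in $[0,\pi/2]$, then $f$ is smooth and $\dim\Sigma=n-1$.

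For the other example, let $Z\subset[\pi/8,\pi/4]$ be the self-similar Cantor set with two pieces of ratio $q<\frac12$. On $[0,\pi/2]$ take
\[
\varrho(\theta)=\min\{\dist(\theta,Z),\tfrac14\}^\alpha.
\]
The arclength $\int\varrho\,d\theta$ maps a gap of $Z$ of length $l$ to an interval of length $c_\alpha l^{1+\alpha}$. It therefore maps $Z$ onto a self-similar Cantor set of ratio $q^{1+\alpha}$. Consequently
\[
\dim\Sigma=n-1+\frac{\log2}{(1+\alpha)\log(1/q)}.
\]
As $q\to\frac12$ this tends to $n-\frac\alpha{1+\alpha}$, which is greater than $n-\alpha$. \qed

\end{document}
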